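# On the First Homology of Complex Hyperbolic Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge 3$ and let $A$ be a finite abelian group. We construct a tower of closed complex hyperbolic manifolds of complex dimension $n$ whose first integral homology group is $A$ and whose injectivity radius tends to infinity. In particular, every complex ball of dimension at least three has smooth compact quotients with perfect fundamental group. Hillman asked for such a quotient in dimension two, and that case remains open. The main ingredient is an Ihara type lemma for the first cohomology modulo $\ell$ of a unitary Shimura variety, proved with the Hodge–Tate period map.

**Contents.** 1. Introduction. 2. Cohomology of ball quotients. 3. An Ihara type lemma. 4. Choosing the level.

## 1. Introduction.

### 1.1. The main results.

Let $\mathbb B^n$ be the unit ball in $\mathbb C^n$. A closed complex hyperbolic manifold of dimension $n$ is a quotient $X=\Gamma\backslash\mathbb B^n$ by a torsion-free cocompact lattice $\Gamma\subset\mathrm{PU}(n,1)$. It is an aspherical smooth projective variety.

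For congruence lattices the rank of $H_1(X,\mathbb Z)$ can be studied with automorphic forms. Lattices defined by hermitian forms over a CM field have congruence subgroups of positive first Betti number (Kazhdan [Ka]). For congruence lattices defined by division algebras of odd prime degree that number vanishes (Clozel [Cl]). The latter lattices embed in prosolvable groups, so they are never perfect. Automorphic forms in characteristic zero do not see the torsion of $H_1(X,\mathbb Z)$, and Hillman [Hi] raised the following question for $n=2$.

**Question.** *Is there a closed complex hyperbolic manifold $X$ of dimension $n$ with $H_1(X,\mathbb Z)=0$?*

We know of no earlier example in any dimension. We give a positive answer for all $n\geq 3$, in a stronger form.

**Theorem A.** *Let $n\ge3$ and let $A$ be a finite abelian group, possibly trivial. There is a tower of finite coverings $\cdots\to X_2\to X_1$ of closed complex hyperbolic manifolds of dimension $n$ such that $H_1(X_j,\mathbb Z)\cong A$ for all $j$, and the injectivity radius of $X_j$ tends to infinity.*

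*Remark 1.1.* We do not settle Hillman's original case $n=2$. Our argument uses a totally isotropic plane in a local hermitian space of dimension $n+1$.

*Remark 1.2.* Theorem A may be compared with Cooper's problem on hyperbolic homology $3$-spheres of large injectivity radius. Rational homology spheres of this kind were found by Calegari–Dunfield [CD] and Boston–Ellenberg [BE]. Brock–Dunfield [BD] found integral ones whose injectivity radius is large at most points.

Theorem A comes from a computation of $H_1$ for certain congruence lattices. Let $F\ne\mathbb Q$ be a totally real field with ring of finite adèles $\mathbb A_f$, and let $E/F$ be a CM extension. Let $(V,h)$ be a hermitian space over $E$ of dimension $N=n+1\ge4$, of signature $(n,1)$ at one real place $\tau_0$ and positive definite at the others. Put $G=\mathrm{SU}(V,h)$. For a compact open subgroup $K\subset G(\mathbb A_f)$, the group $\Gamma_K=G(F)\cap K$ is a cocompact lattice in $\mathrm{SU}(n,1)$. It is dense in $K$ by strong approximation.

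We shall use finite places $v$ of $F$ subject to the following condition.

**(In)** *The place $v$ is inert in $E$. Its residue characteristic $p$ is at least $5$, splits completely in $F$ and is unramified in $E$. The space $V\otimes_{\mathbb Q}\mathbb Q_p$ contains a self-dual lattice.*

For such a place $F_v=\mathbb Q_p$, and $V_v$ contains two orthogonal hyperbolic planes. Fix a unit $\xi\in E_v$ with $\bar\xi=-\xi$ and vectors $e_1,e_2,f_1,f_2\in V_v$ with
$$h(e_i,e_j)=h(f_i,f_j)=0,\qquad h(e_i,f_j)=\xi\,\delta_{ij}.$$
Let $V_0$ be the orthogonal complement of these four vectors. Define
$$H_v\cong \mathrm{SL}_2(\mathbb Z_p)\times\mathrm{SL}_2(\mathbb Z_p)\subset G(F_v)$$
by letting the first factor act on the basis $(e_1,f_1)$, the second on the basis $(p^{-1}e_2,f_2)$, and both trivially on $V_0$. The factor $p^{-1}$ is essential.

For a profinite group $K$ we write $K^{\mathrm{ab}}$ for its largest abelian profinite quotient.

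**Theorem B.** *Let $K\subset G(\mathbb A_f)$ be a compact open subgroup.*

1. *Assume that $K\supset H_v$ for a place $v\mid p$ satisfying* **(In)**. *Then every homomorphism from $\Gamma_K$ to a finite abelian group of order prime to $p$ extends continuously to $K$.*
2. *Assume this for two places of different residue characteristics. Then the profinite completion of $H_1(\Gamma_K,\mathbb Z)$ is $K^{\mathrm{ab}}$.*

### 1.2. Outline of the proof.

Fix a prime $\ell\ne p$ and consider the smooth representation
$$\mathcal H=\varinjlim_K H^1(\Gamma_K,\mathbb F_\ell)$$
of $G(\mathbb A_f)$. Theorem B follows from the vanishing of $\mathcal H^{H_v}$.

With complex coefficients, the low degree cohomology of these lattices is described by theta lifts (*cf.* [Ka], [BMM]). The lifts from $\mathrm U(1)$ which occur in degree one have rank one in the sense of Howe [Ho]. Modulo $\ell$, the vanishing theorems of Boyer [Bo] and Caraiani–Scholze [CS] apply after localization at suitably generic maximal ideals of a Hecke algebra, whereas we need to treat all classes.

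In §2 we show directly that $\mathcal H$ has rank at most one at $v$. Using formal models constructed by Scholze [Sc], we prove that a class in $H^1$ is determined by its restriction to the inverse image of one line under the Hodge–Tate period map. The description in [CS] of the fibres of that map then controls the action of the unipotent elements which fix the line.

In §3 we deduce that a vector fixed by $H_v$ is fixed by one more unipotent element, hence by $G(F_v)$. We conclude with the congruence subgroup property for $S$-arithmetic groups. This last step follows the classical proof of Ihara's lemma ([Ih], [Ri]).

In §4 we construct levels $K$ with $K^{\mathrm{ab}}\cong A$ for which $\Gamma_K$ has no non-trivial element of small translation length.

## 2. Cohomology of ball quotients.

In this section and the next, $v\mid p$ satisfies **(In)** and $\ell\neq p$.

### 2.1. Statement of the rank theorem.

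Put $W=E_ve_1\oplus E_ve_2$ and $W'=E_vf_1\oplus E_vf_2$, so that $V_v=W\oplus V_0\oplus W'$. We take $h$ linear in the first variable.

To a hermitian matrix $B=\left(\begin{smallmatrix}s&z\\ \bar z&t\end{smallmatrix}\right)$ over $E_v$ attach the endomorphism $\nu_B$ of $V_v$ which kills $W^\perp=W\oplus V_0$ and sends $f_j$ to $\sum_iB_{ij}e_i$. The elements $1+\nu_B$ form an abelian subgroup $Z\subset G(F_v)$, which we identify with the additive group of these matrices. For $y=y_1f_1+y_2f_2$ we have $h(\nu_By,y)=\xi B[y]$, where
$$B[y]=s\,y_1\bar y_1+t\,y_2\bar y_2+\mathrm{Tr}_{E_v/\mathbb Q_p}(z\bar y_1y_2).\tag{1}$$
For $y\ne0$ put $Z_y=\{B\in Z: B[y]=0\}$.

**Theorem 2.1.** *Let $Z_0\subset Z$ be a compact open subgroup and let $\chi:Z_0\to\overline{\mathbb F}_\ell^\times$ be a character occurring in $\mathcal H\otimes\overline{\mathbb F}_\ell$. Then $\chi$ is trivial on $Z_0\cap Z_y$ for some non-zero $y\in W'$.*

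### 2.2. The Hodge–Tate period map.

Let $\widetilde G$ be the $\mathbb Q$-group of unitary similitudes of $V$ with rational multiplier. It defines a Shimura datum of PEL type which is unramified at $p$. Its Shimura varieties $\mathrm{Sh}_U$ are projective of dimension $n$.

If $U$ is neat, the neutral component of $\mathrm{Sh}_U(\mathbb C)$ is $\Gamma_K\backslash\mathbb B^n$ with $K=U\cap G(\mathbb A_f)$. The group $G(F_v)$ preserves the tower of neutral components. Hence $\mathcal H$ is a direct limit, over neat tame levels $U^p$, of $G(F_v)$-equivariant quotients of the spaces
$$\mathcal H(U^p)=\varinjlim_{U_p}H^1(\mathrm{Sh}_{U^pU_p},\mathbb F_\ell).$$
Since $Z_0$ is pro-$p$, taking $\chi$-isotypic parts is exact. It therefore suffices to prove Theorem 2.1 for $\mathcal H(U^p)$, with $U^p$ fixed and sufficiently small.

Choose $\iota:\overline{\mathbb Q}\hookrightarrow\mathbb C_p$ such that $\iota\tau_0$ induces $v$, and let $\mathcal S_{U_p}$ be the adic space of $\mathrm{Sh}_{U^pU_p}$ over $\mathbb C_p$. By [Sc, Theorem 4.1.1] and [CS, §2.1] there are a perfectoid space $\mathcal S\sim\varprojlim\mathcal S_{U_p}$ and an equivariant Hodge–Tate period map
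$$\pi:\mathcal S\longrightarrow\mathbb P .$$
It sends an abelian variety with trivialized Tate module to its Lie algebra, viewed as a subspace of $V\otimes_{\mathbb Q}\mathbb C_p=\bigoplus_\sigma V_\sigma$. We ignore Tate twists.

At the definite places the components of this subspace are zero or everything. At the two embeddings $\sigma,\bar\sigma$ of $E_v$, suitably labelled, they are a line $x\subset V_\sigma$ and its orthogonal $x^\perp\subset V_{\bar\sigma}$. Thus $\mathbb P$ is the $n$-dimensional projective space of lines in $V_\sigma$.

We use the following four results.

**(a)** If $\Omega\subset\mathbb P$ is quasi-compact and open, then $\pi^{-1}(\Omega)$ comes from a finite level, and its étale cohomology is the direct limit of the cohomology at finite levels. In particular $H^1(\mathcal S,\mathbb F_\ell)=\mathcal H(U^p)$.

**(b)** ([Sc, Lemma 2.1.1 and the proof of Theorem 4.3.1].) Let $j:\mathbb P\to\mathbb P^M$ be the map given by Plücker coordinates. For $U_p$ small enough, $\mathcal S_{U_p}$ has a flat projective formal model $\mathfrak X$ with an ample line bundle $\mathfrak L$, such that the coordinates of $j\circ\pi$ descend modulo $p$ to generating sections of $\mathfrak L/p$.

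These sections define a morphism $\bar\pi:\mathfrak X_{\overline{\mathbb F}_p}\to\mathbb P^M_{\overline{\mathbb F}_p}$, compatible with $j\circ\pi$ under specialization. It is finite because $\mathfrak L$ is ample.

**(c)** ([SW, Theorem B].) Let $\mathbf C/\mathbb C_p$ be complete and algebraically closed. The rational Tate module and the Lie algebra give an equivalence between $p$-divisible groups over $\mathcal O_{\mathbf C}$ up to isogeny and pairs $(T,\mathfrak t)$. Here $T$ is a finite-dimensional $\mathbb Q_p$-vector space and $\mathfrak t\subset T\otimes\mathbf C$ is a subspace.

In particular a point $x\in\mathbb P(\mathbf C)$ defines a $p$-divisible group $\mathcal G_x$ with polarization and endomorphisms.

**(d)** ([CS, §4.3, Theorem 4.4.4 and its proof].) Let $\bar x$ be a geometric point of $\mathbb P$ with underlying rank one point $x\in\mathbb P(\mathbf C)$, and let $\kappa$ be the residue field of $\mathcal O_{\mathbf C}$. Let $\mathfrak I_x$ be the formal Igusa variety over $\mathcal O_{\mathbf C}$. It classifies abelian schemes $\mathcal A$ with PEL structure of tame level $U^p$, up to $p$-power isogeny, together with a compatible quasi-isogeny $\mathcal A[p^\infty]\to\mathcal G_x$. The natural map from its generic fibre to $\mathcal S$, and specialization, give isomorphisms
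$$(R^i\pi_*\mathbb F_\ell)_{\bar x}\cong H^i(\mathfrak I_{x,\mathbf C},\mathbb F_\ell)\cong H^i(\mathfrak I_{x,\kappa},\mathbb F_\ell).$$

### 2.3. A Lefschetz theorem.

Consider the line $L=\mathbb P(W_\sigma)$ and the complementary subspace $L'=\mathbb P((V_0\oplus W')_\sigma)$, of dimension $n-2$.

**Lemma 2.2.** *For $U_p$ small enough, $\mathcal S_{U_p}$ contains a curve $\Sigma$, obtained by taking successive smooth ample divisors, whose inverse image in $\mathcal S$ does not meet $\pi^{-1}(L')$.*

*Proof.* Take $\mathfrak X$ as in (b). The reduction of $j(L')$ has dimension at most $n-2$. So does its inverse image $Y$ under the finite map $\bar\pi$. Every point of $\pi^{-1}(L')$ specializes into $Y$.

For $r$ large, $\mathfrak L^r$ is very ample and its sections on the special fibre lift to $\mathfrak X$. Choose $n-1$ sections on the special fibre with no common zero on $Y$. Their lifts form a non-empty $p$-adically open, hence Zariski dense, subset of $H^0(\mathcal S_{U_p},\mathfrak L^r)^{n-1}$. By Bertini's theorem we can choose lifts whose successive intersections are smooth of the expected dimension. The resulting curve specializes outside $Y$. ∎

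**Proposition 2.3.** *The restriction map $H^1(\mathcal S,\mathbb F_\ell)\to H^1(L,(R\pi_*\mathbb F_\ell)|_L)$ is injective.*

*Proof.* Write the homogeneous coordinates on $\mathbb P$ as $(w,u,w')$, following $V_v=W\oplus V_0\oplus W'$. For $r\in\mathbb Z$ put
$$\Omega_r=\{\max(\|u\|,\|w'\|)\le|p|^r\|w\|\}.$$
These quasi-compact open sets have union $\mathbb P\setminus L'$ and intersection $L$. By continuity of étale cohomology [Hu, §2.4],
$$H^1(L,(R\pi_*\mathbb F_\ell)|_L)=\varinjlim_r H^1(\pi^{-1}\Omega_r,\mathbb F_\ell).$$
So we must show that a class $c$ vanishing on some $\pi^{-1}\Omega_r$ is zero.

Let $\Sigma$ be as in Lemma 2.2. Its inverse image in $\mathcal S$ is quasi-compact, so it lies in $\pi^{-1}\Omega_{r_0}$ for some $r_0$. Let $g\in G(F_v)$ act by $p^{-1},1,p$ on $W,V_0,W'$ respectively. Then $g\Omega_i\subset\Omega_{i+1}$ for all $i$. Hence a translate $c'$ of $c$ by a power of $g$ vanishes on $\pi^{-1}\Omega_{r_0}$.

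By (a), the class $c'$ comes from a class on some $\mathcal S_{U'_p}$ which vanishes on the inverse image $\Sigma'$ of $\Sigma$. The map $\mathcal S_{U'_p}\to\mathcal S_{U_p}$ is finite étale, so $\Sigma'$ is again obtained by taking successive smooth ample divisors. By the weak Lefschetz theorem, restriction to $\Sigma'$ is injective on $H^1$. Thus $c'=0$, and $c=0$. ∎

### 2.4. The action on the stalks.

The group $Z$ fixes $W$ pointwise. It therefore acts trivially on $L$, and acts on the sheaves $(R^i\pi_*\mathbb F_\ell)|_L$.

**Proposition 2.4.** *For every geometric point $\bar x$ of $L$ there is a non-zero $y\in W'$ such that $Z_y$ acts trivially on all the stalks $(R^i\pi_*\mathbb F_\ell)_{\bar x}$.*

*Proof.* By (c), the element $1+\nu_B$ is a self-quasi-isogeny of $\mathcal G_x$. It acts on $\mathfrak I_x$ by composition, compatibly with its action on $\mathcal S$. If $\nu_B$ induces zero on the special fibre $\mathcal G_{x,\kappa}$, then $1+\nu_B$ acts trivially on $\mathfrak I_{x,\kappa}$, hence on the stalks by (d). So we look for $y$ such that $\nu_B$ reduces to zero for all $B\in Z_y$.

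Only the factor of $\mathcal G_x$ at $v$ matters. It corresponds to the pair $(V_v,\,x\oplus x^\perp)$. Since $x\subset W_\sigma$, we have $x^\perp\supset (W^\perp)_{\bar\sigma}\supset W_{\bar\sigma}$. We obtain a subobject and a quotient
$$\mathcal G_+=(W,\ x\oplus W_{\bar\sigma}),\qquad \mathcal G_-=\big(V_v/W^\perp,\ 0\oplus x^\perp/(W^\perp)_{\bar\sigma}\big).$$
Both have height $4$, their dimensions are $3$ and $1$, and the polarization makes them Cartier dual. Every $E_v$-linear map $V_v/W^\perp\to W$ is a morphism of pairs $\mathcal G_-\to\mathcal G_+$, and $\nu_B$ factors through such a map.

We normalize slopes so that étale groups have slope $0$ and multiplicative groups have slope $1$. Over $\kappa$ there is no non-zero morphism between groups with no common slope. There are two cases.

*Case 1: the line $x$ is not defined over $E_v$.* A non-zero étale quotient of $\mathcal G_-$ would give a proper $E_v$-subspace of $V_v/W^\perp$ whose base change contains the Lie algebra. The line $x^\perp/(W^\perp)_{\bar\sigma}$, and hence $x$, would then be defined over $E_v$.

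So $\mathcal G_-$ is connected of dimension $1$ and height $4$. Its only slope is $1/4$, and the only slope of $\mathcal G_+$ is $3/4$. Thus every $\nu_B$ reduces to zero, and any $y$ will do.

*Case 2: the line $x$ is spanned by a vector $e\in W$.* The slope $1$ part of $\mathcal G_-$ carries an action of $E_v$, so its height is even. That height equals its dimension, which is at most $1$. Hence $\mathcal G_-$ has no slope $1$, and dually $\mathcal G_+$ has no slope $0$.

Choose a non-zero $y\in W'$ with $h(e,y)=0$. Then $e^\perp=W^\perp\oplus E_vy$ and $W\cap y^\perp=E_ve$. For $B\in Z_y$ it follows that $\nu_B(e^\perp)\subset E_ve$. Composing with a projection $W\to E_ve$, we can write $\nu_B=\nu_1+\nu_2$, where $\nu_1,\nu_2:V_v/W^\perp\to W$ are $E_v$-linear, $\nu_1$ has image in $E_ve$, and $\nu_2$ kills $e^\perp$.

The morphism $\nu_1$ factors through the multiplicative group attached to $(E_ve,\ E_ve\otimes_{\mathbb Q_p}\mathbf C)$. The morphism $\nu_2$ factors through the étale group attached to $(V_v/e^\perp,0)$. By the statement on slopes, both reduce to zero. ∎

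### 2.5. Proof of Theorem 2.1.

Suppose that $\chi$ is non-trivial on $Z_0\cap Z_y$ for every $y\neq 0$. Let $\mathfrak a$ be the maximal ideal defined by $\chi$ in the abstract group algebra $\overline{\mathbb F}_\ell[Z_0]$, and put $\mathcal R^i=(R^i\pi_*\mathbb F_\ell)|_L\otimes\overline{\mathbb F}_\ell$.

By Proposition 2.4, each stalk of $\mathcal R^i$ is killed by $[B]-1$ for some $B\in Z_0$ with $\chi(B)\ne1$. This element is not in $\mathfrak a$, so the localization $\mathcal R^i_{\mathfrak a}$ is zero.

The cohomology of $L$ commutes with filtered direct limits, hence with localization. The Leray spectral sequence and Proposition 2.3 give
$$(\mathcal H(U^p)\otimes\overline{\mathbb F}_\ell)_{\mathfrak a}=0.$$
A non-zero $\chi$-eigenvector would survive localization at $\mathfrak a$. Therefore $\chi$ does not occur. ∎

## 3. An Ihara type lemma.

### 3.1. The local step.

**Proposition 3.1.** *A vector $c\in\mathcal H$ fixed by $H_v$ is fixed by $G(F_v)$.*

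*Proof.* Put
$$Z_0=\left\{\begin{pmatrix}s&z\\ \bar z&t\end{pmatrix}: s\in\mathbb Z_p,\ t\in p^{-1}\mathbb Z_p,\ z\in p^{-1}\mathcal O_{E_v}\right\},$$
and let $D\subset Z_0$ be the subgroup where $z=0$. Then $D\subset H_v$. We claim that
$$Z_0=D+(Z_0\cap Z_y)\quad\text{for every }y\ne0.\tag{2}$$
It suffices to show that $B\mapsto B[y]$ has the same image on $D$ as on $Z_0$. This is clear from (1) if $y_1y_2=0$.

Otherwise let $a,b$ be the valuations of $y_1,y_2$. They are integers because $E_v/\mathbb Q_p$ is unramified. The image of $D$ is $p^{\min(2a,\,2b-1)}\mathbb Z_p$, and the trace term in (1) has valuation at least $a+b-1$. If $a\ge b$, then $a+b-1\ge2b-1$. If $a\le b-1$, then $a+b-1\ge2a$. This proves (2).

Decompose $c$ into eigenvectors for $Z_0$. Each character that appears is trivial on $D$, and by Theorem 2.1 it is trivial on some $Z_0\cap Z_y$. By (2) it is trivial. So $c$ is fixed by $Z_0$.

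Put $e_2'=p^{-1}e_2$. The element $u\in Z_0$ with $s=t=0$ and $z=p^{-1}$ acts by
$$f_1\mapsto f_1+e_2',\qquad f_2\mapsto f_2+p^{-1}e_1 .$$
Let $\omega\in H_v$ send $(e_1,f_1)$ to $(-f_1,e_1)$ and $(e_2',f_2)$ to $(-f_2,e_2')$. Then $u$ and $\omega u\omega^{-1}$ preserve the plane with basis $(e'_2,f_1)$, and act on it by
$$\begin{pmatrix}1&1\\0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&0\\-p^{-1}&1\end{pmatrix}.$$
The product of these matrices has trace $2-p^{-1}$, which is not integral. Hence the stabilizer of $c$ in $G(F_v)$ is open and non-compact.

By a theorem of Tits [Pr], every proper open subgroup of the group of points of a simply connected, isotropic, almost simple group over a local field is compact. So the stabilizer is $G(F_v)$. ∎

### 3.2. The global step.

Let $\widehat G$ be the completion of $G(F)$ for the topology defined by its arithmetic subgroups. There is an exact sequence
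$$1\to C\to\widehat G\to G(\mathbb A_f)\to1,$$
in which the inverse image of $K$ is the profinite completion $\widehat\Gamma_K$. Since $C=\bigcap_K\widehat\Gamma_K$, we have $\mathcal H=\mathrm{Hom}_{\mathrm{cont}}(C,\mathbb F_\ell)$, with $G(\mathbb A_f)$ acting by conjugation.

We need three known facts about our group $G=\mathrm{SU}(V,h)$, where $\dim V\geq 4$.

**(e)** The group $G(F)$ is perfect [PlR, §9.1].

**(f)** Let $S$ be a finite set of places containing the archimedean ones. Every topological central extension by $\mathbb R/\mathbb Z$ of the adelic points of $G$ away from $S$ which splits over $G(F)$ is trivial. This is the main theorem of [PrR], which applies because $G(F_{\tau_0})=\mathrm{SU}(n,1)$ is not simply connected.

**(g)** Let $S$ consist of $v$ and the archimedean places. Then every $S$-arithmetic subgroup of $G(F)$ is a congruence subgroup. Indeed the $S$-rank is at least $2$, so the $S$-congruence kernel is central by a theorem of Rapinchuk and Tomanov (*cf.* [PlR, §9.5]). It is then trivial by (e) and (f).

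**Theorem 3.2.** *We have $\mathcal H^{H_v}=0$.*

*Proof.* By Proposition 3.1 it suffices to show that $\mathcal H_0=\mathcal H^{G(F_v)}$ vanishes. For $c\in\mathcal H_0$, pushing out along $c$ gives a topological central extension $\delta(c)$ of $G(F_v)$ by $\mathbb F_\ell$. Its class is additive in $c$.

We first show that $\delta$ is injective. Suppose that $c\ne0$ and that $\delta(c)$ splits. Choose a compact open subgroup $K^v$ away from $v$ which fixes $c$. Let $\mathcal E$ be the quotient by $\ker c$ of the inverse image of $G(F_v)\times K^v$ in $\widehat G$. It is a central extension of $G(F_v)\times K^v$ by $\mathbb F_\ell$. The $S$-arithmetic group
$$\Gamma_S=G(F)\cap(G(F_v)\times K^v)$$
is dense in it.

Since $G(F_v)$ is perfect, its splitting is unique, so the image of the splitting is a closed normal subgroup of $\mathcal E$. The quotient is a profinite extension of $K^v$ by $\mathbb F_\ell$ in which $\Gamma_S$ is dense. Therefore $\widehat\Gamma_S\to K^v$ is not injective, contradicting (g).

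If $g\in G(\mathbb A_f)$ has trivial component at $v$, conjugation by a lift of $g$ identifies $\delta(gc)$ with $\delta(c)$. By injectivity, $G(\mathbb A_f)$ acts trivially on $\mathcal H_0$.

Finally let $c\in\mathcal H_0$, viewed as a character with values in $\mathbb R/\mathbb Z$. It defines a central extension of $G(\mathbb A_f)$ which splits over $G(F)$. By (f) this extension is trivial, which means that $c$ extends to a continuous character of $\widehat G$. That character vanishes on the dense subgroup $G(F)$ by (e). Hence $c=0$. ∎

### 3.3. Proof of Theorem B.

For (1), it suffices to consider a homomorphism $\phi:\Gamma_K\to\mathbb Z/\ell^r\mathbb Z$ with $\ell\ne p$. It extends to $\widehat\Gamma_K$, and its restriction to $C$ is $K$-invariant. If this restriction were non-zero, a suitable multiple of it would be a non-zero element of $\mathcal H^K\subset\mathcal H^{H_v}$. This contradicts Theorem 3.2. So $\phi$ factors through $\widehat\Gamma_K/C=K$.

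Under the assumption of (2), every prime $\ell$ differs from one of the two residue characteristics. Thus $\Gamma_K$ and $K$ have the same finite abelian quotients. ∎

## 4. Choosing the level.

From now on we take
$$F=\mathbb Q(\sqrt5),\qquad E=\mathbb Q(\zeta_5),\qquad h=\mathrm{diag}\Big(1,\dots,1,\tfrac{1-\sqrt5}{2}\Big).$$
The form $h$ is unimodular and has the required signatures. The places of $F$ above $19$ and $29$ satisfy **(In)**. All residue fields of $F$ have at least four elements.

### 4.1. Perfect compact open subgroups.

We call a profinite group $P$ *perfect* if $P^{\mathrm{ab}}=1$. For every finite place $w$ of $F$ the group $\mathrm{SL}_2(\mathcal O_w)$ is perfect. Indeed it is generated by elementary matrices, and these are commutators because there is a unit $a$ for which $a^2-1$ is a unit.

**Lemma 4.1.** *Let $K'\subset G(F_w)$ be a compact open subgroup and let $H\subset K'$ be an infinite closed perfect subgroup. Then the closed normal subgroup $P$ of $K'$ generated by $H$ is open and perfect.*

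*Proof.* The group $P$ is topologically generated by perfect subgroups, so it is perfect. Let $q$ be the residue characteristic of $w$. Then $P$ is an infinite compact $q$-adic Lie group, and its Lie algebra is a non-zero ideal of $\mathrm{Lie}\,G(F_w)$. The latter is simple over $\mathbb Q_q$, so $P$ is open. ∎

Every $G(F_w)$ contains a copy of $\mathrm{SL}_2(F_w)$, since $N\geq 3$. By the lemma it has a perfect compact open subgroup. If $w$ satisfies **(In)**, we can take this subgroup to contain $H_w$.

For almost all $w$ the group $G(\mathcal O_w)$ is itself perfect. This is because its reduction $G(k_w)$ is perfect and has no non-zero coinvariants on the successive quotients $\mathrm{Lie}\,G(k_w)$ of the congruence filtration.

### 4.2. Level structures at split places.

Call $w$ *split* if it lies above a prime $q\equiv1\pmod 5$. The choice of a place $\tilde w$ of $E$ above $w$ identifies $G(\mathcal O_w)$ with $\mathrm{SL}_N(\mathbb Z_q)$. Let $K(q)$ be its principal congruence subgroup of level $q$.

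For $i=1,2$ let $\rho_i:\mathrm{SL}_2\to\mathrm{SL}_N$ be the sum of $i$ copies of the standard representation and $N-2i$ copies of the trivial one. This uses $N\ge4$.

**Lemma 4.2.** *If $w$ is split and $q\equiv1\pmod m$, then $G(\mathcal O_w)$ has an open subgroup with abelianization $\mathbb Z/m\mathbb Z$.*

*Proof.* Let $\mu$ be the group of matrices $\mathrm{diag}(1,1,a,a^{-1},1,\dots,1)$ with $a^m=1$. It commutes with $H=\rho_1(\mathrm{SL}_2(\mathbb Z_q))$. Apply Lemma 4.1 to $H\subset H\mu K(q)$. We get an open perfect subgroup $P\subset HK(q)$ normalized by $\mu$. Reducing modulo $q$ shows that $P\cap\mu=1$. Hence $(P\mu)^{\mathrm{ab}}\cong\mu$. ∎

For a split place $w$, let $P_{w,i}$ be the open perfect subgroup obtained by applying Lemma 4.1 to
$$\rho_i(\mathrm{SL}_2(\mathbb Z_q))\subset\rho_i(\mathrm{SL}_2(\mathbb Z_q))K(q).$$

**Lemma 4.3.** *For each $R>0$ there is a finite set $S_R$ of places with the following property. Let $w_1,w_2\notin S_R$ be distinct split places, and let $K=\prod_wK_w$ be a compact open subgroup with $K_{w_i}=P_{w_i,i}$ for $i=1,2$. Then every non-trivial element of $\Gamma_K$ has translation length greater than $R$ on $\mathbb B^n$.*

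*Proof.* Suppose that $\gamma\in G(F)$ lies in a compact subgroup of $G(\mathbb A_f)$ and has translation length at most $R$. Its characteristic polynomial $\Phi_\gamma$ lies in $\mathcal O_E[T]$. The roots have absolute value $1$ at the definite place, and are bounded in terms of $R$ at $\tau_0$. So $\Phi_\gamma$ belongs to a finite set $\mathcal P_R$ depending only on $R$.

Say that a monic polynomial of degree $N$, over a field of characteristic other than $2$, is *of type $i$* if it has the form
$$(T-1)^{N-2i}(T^2-aT+1)^i .$$
The parameter $a$ is determined by the coefficient of $T^{N-1}$. Hence a polynomial in $\mathcal O_E[T]$ which is not of type $i$ over $E$ is of type $i$ modulo only finitely many primes. Let $S_R$ consist of the places of $F$ below these primes, for all members of $\mathcal P_R$ and for $i=1,2$.

Now let $\gamma\in\Gamma_K$ have translation length at most $R$. Its reduction modulo $\tilde w_i$ lies in the image of $\rho_i$, so $\Phi_\gamma$ is of type $i$ modulo $\tilde w_i$. Therefore $\Phi_\gamma$ is of both types over $E$.

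Counted with multiplicity, a polynomial of type $1$ has at most two roots different from $1$, while one of type $2$ has none or four. So $\Phi_\gamma=(T-1)^N$. Since $G$ is compact at one real place, $\gamma$ is semisimple, and hence $\gamma=1$. ∎

### 4.3. End of the proof of Theorem A.

Write $A=\prod_{k=1}^r\mathbb Z/m_k\mathbb Z$. Define a compact open subgroup $K_0=\prod_wK_w$ as follows.

- At one place $v$ above $19$ and one above $29$, take a perfect compact open subgroup containing $H_v$.
- At $r$ distinct split places, above primes $q_k\equiv1\pmod{5m_k}$, take the subgroups given by Lemma 4.2.
- At all other places take a perfect compact open subgroup, equal to $G(\mathcal O_w)$ for almost all $w$.

Then $K_0^{\mathrm{ab}}\cong A$.

For $j\ge1$, choose two distinct split places $w_1,w_2\notin S_j$ at which the factor of $K_{j-1}$ is the perfect group $G(\mathcal O_{w_i})$. Obtain $K_j\subset K_{j-1}$ by replacing these two factors with $P_{w_1,1}$ and $P_{w_2,2}$. We still have $K_j^{\mathrm{ab}}\cong A$.

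By Lemma 4.3, every non-trivial element of $\Gamma_{K_j}$ has translation length greater than $j$. In particular $\Gamma_{K_j}$ acts faithfully and freely on $\mathbb B^n$. The quotient $X_j=\Gamma_{K_j}\backslash\mathbb B^n$ is therefore a closed complex hyperbolic manifold with fundamental group $\Gamma_{K_j}$ and injectivity radius greater than $j/2$. These manifolds form a tower of finite coverings.

By Theorem B(2), the finitely generated abelian group $H_1(X_j,\mathbb Z)$ has profinite completion $A$. Hence $H_1(X_j,\mathbb Z)\cong A$. ∎
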